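\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\al}{{\boldsymbol\alpha}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Low moments of Hecke eigenvalue sums in higher rank}
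\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ range, with harmonic weights, over the Hecke--Maass newforms on
$GL(d)$ of prime level $N$ and bounded Laplace eigenvalue, where $d\geq3$.
We prove matching upper and lower bounds for the low moments of
$\sum_{m\leq x}\lambda_\pi(m)$, unconditionally and for every $x$ up to a
constant multiple of the conductor. In particular, the mean absolute value
has order $\sqrt x/(\log\log 10L)^{1/4}$, where $L=\min\{x,N/x\}$.
After a twist by the Liouville function, better than square-root
cancellation persists beyond the conductor.
\end{abstract}

\maketitle

\section{Introduction}

Harper \cite{HarperLow} showed that the partial sums of a Steinhaus
\textit{random multiplicative function} (RMF) are typically smaller than
$\sqrt x$, by a factor $(\log\log x)^{1/4}$ which comes from critical
multiplicative chaos. Leung \cite{Leung} extended this to RMFs attached to
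Euler products of any degree. One of his examples, the Sato--Tate model for
$SU(d)$, is meant to describe the Hecke eigenvalues of cusp forms on $GL(d)$.
In this paper we treat the cusp forms themselves.

\begin{definition}[Harmonic average]
Fix $d\geq3$ and $R\geq1$. For a prime $N$, let $\mathcal F_N$ be the set of
cuspidal automorphic representations $\pi$ of $PGL(d)$ over $\mathbb Q$ which
have conductor $N$, are spherical at infinity, and have Laplace eigenvalue
$\Lambda_\pi\leq R$. Write $L(s,\pi)=\sum_m\lambda_\pi(m)m^{-s}$ and
$L(1,\pi,\Ad):=\operatorname{Res}_{s=1}L(s,\pi\times\widetilde\pi)$.
The \textit{harmonic average} of $f:\mathcal F_N\to\C$ is
\begin{align*}
 \E^h[f]:=\Bigg(\sum_{\pi\in\mathcal F_N}\frac1{L(1,\pi,\Ad)}\Bigg)^{-1}
 \sum_{\pi\in\mathcal F_N}\frac{f(\pi)}{L(1,\pi,\Ad)}.
\end{align*}
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $R$ be sufficiently large in terms of $d$. There is a
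constant $c=c(d,R)>0$ such that, uniformly for primes $N$, for
$1\leq x\leq cN$ and for $0\leq q\leq1$, we have
\begin{align*}
 \E^h\Bigg[\bigg|\sum_{m\leq x}\lambda_\pi(m)\bigg|^{2q}\Bigg]
 \asymp_{d,R}
 \Bigg(\frac{x}{1+(1-q)\sqrt{\log\log(10L)}}\Bigg)^q,
 \qquad L:=\min\{x,N/x\}.
\end{align*}
\end{theorem}

We assume neither the Ramanujan conjecture nor any hypothesis on zeros.
By the inequalities of Markov and Paley--Zygmund, the sum has order
$\sqrt x/(\log\log10L)^{1/4}$ for a positive harmonic proportion of the
family. In the range of the theorem, it is $o(\sqrt x)$ outside a set of
harmonic measure $o(1)$ if and only if both $x$ and $N/x$ tend to infinity.

For Dirichlet characters modulo a prime $r$, Harper proved the corresponding
upper bound in \cite{HarperChar}, and the lower bound for $x\leq r^{0.499}$
in \cite{HarperLower}, where an extension to $x\leq0.99r$ is announced. On
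$GL(2)$, upper bounds are due to Hamdan--Leung--Wong \cite{HLW} in the level
aspect and to Xu--Zheng \cite{XZ} in the weight and eigenvalue aspects. The
former expect a matching lower bound, and the latter predict an upper bound
in higher rank. We know of no earlier sharp lower bound in a family of degree
greater than one when $x$ is a power of the conductor, and of no earlier sharp
bound in either direction when $d\geq3$.

The dual length $N/x$ appears because of the functional equation. Harper
\cite{HarperChar} conjectured that it disappears for character sums twisted
by the M\"obius function, and that his upper bound then holds up to any fixed
power of the conductor. Wang--Xu \cite{WX} deduced the Liouville version from
the generalized Riemann hypothesis and the Ratios Conjecture. In our family
the conductor can be passed with much less. Put
\begin{align*}
 D_q(y):=1+(1-q)\sqrt{\log\log(10y)}\qquad(y\geq1).
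\end{align*}

\begin{theorem}\label{thm:liouville}
Let $d,R$ be as in Theorem~\ref{thm:main}, let $N$ be a large prime, let
$0\leq q\leq1$, and put
$\mathcal M_q(x):=\E^h\big[|\sum_{m\leq x}(-1)^{\Omega(m)}\lambda_\pi(m)|^{2q}\big]$.
\begin{enumerate}
\item[\rm(i)] For every $A>0$ and $1\leq x\leq N(\log N)^A$, we have
$\mathcal M_q(x)\ll_{d,R,A}(x/D_q(\log3x))^q$.
\item[\rm(ii)] Suppose that for some $\sigma_0<1$ no Dirichlet $L$-function
vanishes in $\Re s>\sigma_0$. Then there is $\delta=\delta(d,\sigma_0)>0$ such
that $\mathcal M_q(x)\ll_{d,R,\sigma_0}(x/D_q(x))^q$ for
$1\leq x\leq N^{1+\delta}$.
\end{enumerate}
\end{theorem}

Our starting point is an exact orthogonality relation up to the level. The
vanishing of the off-diagonal terms in this range underlies the large sieve
inequalities of Blomer \cite{Blomer} and Jana \cite{Jana}, and we give a short
geometric proof. For the upper bound we follow Harper's strategy
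\cite{HarperChar} of conditioning on the small primes, with the smooth--rough
decomposition of Gorodetsky--Wong \cite{GW}, and we finish with Leung's
Euler-product estimate. For the lower bound we follow \cite{HarperLower} in
correlating the sum with a Perron integral $T(x)$ that carries a barrier. We
choose a barrier to which a prime-by-prime Gaussian replacement, in the spirit
of \cite[Lemma~2.3]{Leung}, applies directly.

The main difficulty is the fourth moment of $T(x)$. Orthogonality and the
functional equation both fail to reach it when $x$ is close to $\sqrt N$.
We show that beyond the level the only obstruction to a large sieve bound is
correlation with the major arcs; Iwaniec--Li \cite{IL} found a related
phenomenon for $\Gamma_1(N)$ in degree two. The major arcs cancel in the
Jacobi--Trudi type determinant
\begin{align*}
 T(x)^2-T(\rho x)T(x/\rho),
\end{align*}
and this moves the problem away from the self-dual length. A second difficulty
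is that positivity cannot remove the Eisenstein series from a lower bound. We
detect them by a relation among their Satake parameters, adapting an idea of
Lindenstrauss--Venkatesh \cite{LV}, and so need no supercuspidal component.

\medskip
\noindent\textit{Notation.}
Implied constants may depend on $d$ and on fixed test functions. We write
$e(t):=e^{2\pi it}$, $\tau$ for the divisor function, and
$\|\cdot\|_{\mathcal S_k}$ for the Schatten norms. Given $P\geq2$, an integer
is \textit{smooth} if all its prime factors are at most $P$, and
\textit{rough} if they all exceed $P$. In sums, $r$ and $r'$ run over rough
integers.

\section{Preparation}

Let $\ba=\diag(a_1,\ldots,a_d)$ have positive integer entries with
$a_{i+1}\mid a_i$. Given vectors $\al(p)\in\C^d$ whose entries have product
$1$, put
\begin{align*}
 s_\ba:=\prod_ps_{(v_p(a_1),\ldots,v_p(a_d))}(\al(p)),\qquad
 \lambda(m):=s_{\diag(m,1,\ldots,1)},\qquad S(x):=\sum_{m\leq x}\lambda(m),
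\end{align*}
where the factors are Schur polynomials. Multiplying $\ba$ by a scalar does
not change $s_\ba$, and we call $\ba$ \textit{reduced} if $a_d=1$. A
\textit{Hecke polynomial} is a finite sum $f=\sum c_\ba s_\ba$ over reduced
$\ba$. Its \textit{height} is the largest $a_1$ that occurs. Pieri's rule reads
\begin{equation}\label{eq:pieri}
 \lambda(m)s_\ba=\sum_\bb s_\bb,\qquad\text{where }
 a_i\mid b_i,\quad b_{i+1}\mid a_i,\quad\det\bb=m\det\ba.
\end{equation}

We evaluate Hecke polynomials in two ways. One is at the Satake parameters of
a unitary automorphic representation $\pi$, where $\lambda(m)=\lambda_\pi(m)$.
The other is in the \textit{Sato--Tate model}, where the $\al(p)$ are the
spectra of independent Haar elements of $SU(d)$. In both cases
$\overline{\al(p)}$ is a permutation of $\al(p)^{-1}$, so complex conjugation
acts in the same way. It preserves heights, and heights are submultiplicative.
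The symbols $\E$, $\PP$ and $\|\cdot\|_k$ refer to the model, and $\E_{>P}$ is
the expectation over the primes $p>P$. The $s_\ba$ with $\ba$ reduced are
orthonormal in the model.

Fourth moments in the model are norms of Hankel matrices.

\begin{lemma}\label{lem:hankel}
For every finitely supported sequence $(c_m)$, we have
\begin{equation}\label{eq:hankel}
 \Big\|\sum_mc_m\lambda(m)\Big\|_4^4=\|(c_{uv})_{u,v\geq1}\|_{\mathcal S_4}^4
 \leq\Big(\sum_m\tau(m)|c_m|^2\Big)^2.
\end{equation}
If $|c_m|\leq1$, then for all $x\geq1$ and $P\geq2$, we have
\begin{equation}\label{eq:conditional}
 \bigg\|\E_{>P}\Big[\Big|\sum_{m\leq x}c_m\lambda(m)\Big|^2\Big]\bigg\|_2
 \ll x\log P.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:pieri}, the product $\lambda(p^k)\lambda(p^l)$ is the sum of the
Schur polynomials of the partitions $(k+l-j,j)$ with $0\leq j\leq\min\{k,l\}$.
Since $d\geq3$, distinct partitions with at most two parts give distinct
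irreducible characters of $SU(d)$. Hence
$\E[\lambda(p^{k_1})\lambda(p^{k_2})\overline{\lambda(p^{k_3})\lambda(p^{k_4})}]$
equals $1+\min_ik_i$ if $k_1+k_2=k_3+k_4$, and vanishes otherwise. This is the
number of $2\times2$ matrices of nonnegative integers with row sums $k_1,k_2$
and column sums $k_3,k_4$. By multiplicativity, the fourth moment is
$\sum c_{uv}c_{u'v'}\overline{c_{uv'}c_{u'v}}$, which is the stated identity.
The inequality is $\|\cdot\|_{\mathcal S_4}\leq\|\cdot\|_{\mathcal S_2}$.

The conditional expectation in \eqref{eq:conditional} equals
$\sum_r|\sum_{m\leq x/r,\ m\text{ smooth}}c_{mr}\lambda(m)|^2$. By
\eqref{eq:hankel}, its $L^2$ norm is at most the number of triples $(u,v,r)$
with $u,v$ smooth and $uvr\leq x$. This is at most
$\sum_{u\text{ smooth}}x/u\ll x\log P$.
\end{proof}

The next lemma converts sums over rough integers into integrals.

\begin{lemma}\label{lem:rough}
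For large $P$ and $1\leq h\leq\log P$, we have
\begin{gather}
 \int_\R\Big|\sum_{r>1}c_rr^{-1/2-it}\Big|^2\frac{dt}{1+t^2/h^2}
 \ll\frac1{\log P}\sum_{r>1}|c_r|^2,\label{eq:rough}\\
 \sum_{r>1}\frac1r\Big|\int_\R b(t)r^{-it}dt\Big|^2
 \ll\frac1{\log P}\int_\R|b(t)|^2(1+t^2/h^2)\,dt.\label{eq:rough-dual}
\end{gather}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:rough} is
\begin{align*}
 \pi h\sum_{r,r'>1}\frac{c_r\overline{c_{r'}}}{\sqrt{rr'}}e^{-h|\log(r/r')|}
 \leq\pi\sum_{r>1}|c_r|^2\sum_{r'>1}\frac h{r'}e^{-h|\log(r/r')|}.
\end{align*}
Every $r'>1$ exceeds $P$. The upper-bound sieve therefore shows that the sum
of $1/r'$ over any interval $[v,e^{1/h}v]$ is $O(1/(h\log P))$. This proves
\eqref{eq:rough}, and \eqref{eq:rough-dual} is its dual.
\end{proof}

Orthogonality applies only to polynomials, so we need an approximation lemma.

\begin{lemma}\label{lem:approx}
Let $J,\sigma\geq1$, and let $K\geq(J\sigma)^{10}$ be a sufficiently large even
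integer. Let $\Psi$ be real on $\R^J$, and holomorphic with $|\Psi|\leq1$ on
$\{v\in\C^J:\max_j|\Im v_j|\leq1/2\}$. Then there are real polynomials $Q,E$
of degree at most $K$ such that $|\Psi-Q|\leq E$ on $\R^J$, and
\begin{align*}
 \|E(v)\|_{16}\leq\exp(-K^{1/4})
\end{align*}
for every real random vector $v$ with $\|v_j\|_k\leq\sigma\sqrt k$ for all $j$
and all $k\geq1$.
\end{lemma}

\begin{proof}
Put $B=24\sigma\sqrt K$, and expand $\Psi$ on $[-B,B]^J$ in products of
Chebyshev polynomials in the variables $v_j/B$. Cauchy's estimate on the
Bernstein ellipses of parameter $e^{1/(4B)}$ bounds a coefficient of total
degree $k$ by $2^Je^{-k/(4B)}$. Let $Q$ be the part of total degree at most
$K$. Since $\sum_{k\geq0}e^{-k/(8B)}\leq9B$, we have
$|\Psi-Q|\leq(18B)^Je^{-K/(8B)}$ on the cube. Outside the cube, we have
$|Q|\leq(18B)^J\max_j(2v_j/B)^K$. We may thus take
\begin{align*}
 E:=2(18B)^J\Big(e^{-K/(8B)}+\sum_{j\leq J}(2v_j/B)^K\Big).
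\end{align*}
Then $\|E(v)\|_{16}\leq2(18B)^J(e^{-\sqrt K/(192\sigma)}+J3^{-K})$, which
suffices.
\end{proof}

Finally, we fix notation for Euler products. Given a large integer $n$, put
$H:=e^n$, $P:=e^H$ and
\begin{gather*}
 F(t):=\prod_{p\leq P}\prod_{j=1}^d(1-\alpha_j(p)p^{-1/2-it})^{-1},\\
 \xi_p(t):=\Re\sum_{j=1}^d\Big(\frac{2\alpha_j(p)}{p^{1/2+it}}
   +\frac{\alpha_j(p)^2}{p^{1+2it}}\Big),\qquad
 Y_k(t):=\sum_{\log p\leq e^k}\xi_p(t)\quad(1\leq k\leq n).
\end{gather*}
Each $Y_k(t)$ is a real Hecke polynomial of height at most $P^2$. In the
model, the $\xi_p(t)$ are independent, centered and $O(p^{-1/2})$, and
\begin{equation}\label{eq:covariance}
 \E[\xi_p(t)\xi_p(t')]=\frac{2\cos((t-t')\log p)}p+O(p^{-3/2}).
\end{equation}
Here we used that the tensor square of the standard representation of $SU(d)$
has no invariants. Consequently, uniformly in $t$, the model satisfies
\begin{equation}\label{eq:basic}
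 |F(t)|^2\asymp e^{Y_n(t)},\qquad
 \E[e^{uY_n(t)}]\asymp_uH^{u^2},\qquad
 \|Y_k(t)\|_l\ll\sqrt{nl}\quad(l\geq1).
\end{equation}
Leung's estimate \cite[Proposition~3.1]{Leung} states that, uniformly for
$0\leq q\leq1$,
\begin{equation}\label{eq:leung}
 \E\Big[\Big(\frac1H\int_\R\frac{|F(t)|^2}{1+t^2}\,dt\Big)^q\Big]
 \ll(1+(1-q)\sqrt n)^{-q}.
\end{equation}
It holds for independent, identically distributed unitary parameters with
$\E[\lambda(p)]=\E[\lambda(p^2)]=0$ and $\E[|\lambda(p)|^2]=1$. In particular,
\eqref{eq:covariance}--\eqref{eq:leung} remain valid when every $\al(p)$ is
replaced by $-\al(p)$.

\section{The spectral estimates}

Let $U$ be the group of upper triangular unipotent matrices. The points of
$\mathfrak H:=GL_d(\R)/\R^\times O(d)$ are written $z=uy$, with $u\in U(\R)$
and $y=\diag(y_1,\ldots,y_{d-1},1)$ positive. The invariant measure is
$\delta_B(y)^{-1}du\,d^\times y$, where $\delta_B(y):=\prod_{i<j}y_i/y_j$.
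Let $\Gamma_0(N)\subseteq PGL_d(\Z)$ consist of the matrices whose last row is
congruent to $(0,\ldots,0,*)$ modulo $N$. For a bounded, compactly supported
function $W$ on $U(\Z)\backslash\mathfrak H$, put
\begin{align*}
 \mathcal P_NW(z):=\sum_{\gamma\in U(\Z)\backslash\Gamma_0(N)}W(\gamma z).
\end{align*}
The norms $\|W\|$ and $\|\mathcal P_NW\|$ are taken in
$L^2(U(\Z)\backslash\mathfrak H)$ and $L^2(\Gamma_0(N)\backslash\mathfrak H)$.

Fix a smooth, compactly supported function $\phi(y)$ with
$\int|\phi|^2d^\times y=1$, and choose $0<c_0<1$ such that all $y_j>c_0$ on its
support. The functions
\begin{align*}
 W_\ba(uy):=\delta_B(y)^{1/2}\phi(\ba y)\,
 e\Big(\sum_{i<d}\frac{a_i}{a_{i+1}}u_{i,i+1}\Big)\qquad(\ba\text{ reduced})
\end{align*}
are orthonormal. For $f=\sum c_\ba s_\ba$, put
$W_f:=\sum\overline{c_\ba}W_\ba$, so that $\|W_f\|^2=\E[|f|^2]$.

The spectral expansion of $\mathcal P_NW_1$ defines a finite measure
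$\mu=\mu_\phi$ on the automorphic spectrum. If an eigenform $\varphi$ belongs
to $\pi$ and $N\nmid a_1$, then unfolding and Shintani's formula
\cite{Shintani} give
$\langle\varphi,\mathcal P_NW_\ba\rangle
=s_\ba(\pi)\langle\varphi,\mathcal P_NW_1\rangle$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
 \int|f|^2d\mu=\|\mathcal P_NW_f\|^2
\end{equation}
whenever $f$ does not involve the prime $N$. This is the spectral side of the
Kuznetsov formula (see \cite{Blomer}). We use three standard facts about $\mu$.

\begin{enumerate}
\item[(a)] Only generic representations contribute. Each has conductor $1$ or
$N$, and is either cuspidal or induced from at least two unitary cuspidal
representations. We write $\int_{\rm cusp}$ and $\int_{\rm Eis}$ for the two
parts. By \cite{LRS,MS}, the local parameters satisfy
$|\alpha_j(p)|\leq p^\theta$ at every prime and $|\Re\nu_j|\leq\theta$ at
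infinity, where $\theta:=\frac12-\frac1{d^2+1}$. In particular,
$\sum_j|\nu_j|^2\ll1+\Lambda_\pi$.

\item[(b)] The Laplacian is local and commutes with left translations. Hence,
for each integer $k\geq1$, the measure $(1+\Lambda_\pi)^{2k}\mu_\phi$ is a
constant multiple of some $\mu_{\phi'}$. Neither the constant nor $\phi'$
depends on $N$, and $\phi'$ admits the same $c_0$.

\item[(c)] Let $\pi\in\mathcal F_N$, and normalize its newform $\varphi_\pi$ so
that the first Whittaker coefficient is the completed Jacquet--Whittaker
function $\mathcal W_\nu$. Then
\begin{align*}
 \mu_\phi(\{\pi\})=\frac{|\langle\mathcal W_\nu,W_1\rangle|^2}{\|\varphi_\pi\|^2},
 \qquad\|\varphi_\pi\|^2\asymp_RN^{d-1}L(1,\pi,\Ad).
\end{align*}
The second relation is the Rankin--Selberg factorization of the Petersson norm
(see \cite[Proposition~3.1]{Zhang}). Its local factors at $\infty$ and $N$ are
$\asymp_R1$, by (a) and the explicit formulas in \cite{Stade,Miyauchi}.
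\end{enumerate}

The parameters $\nu$ in (c) lie in a compact set, on which $\mathcal W_\nu$
varies continuously and is never the zero function. By compactness, there are
finitely many test functions $\phi_i$, independent of $N$, such that for every
fixed $\phi$,
\begin{equation}\label{eq:weights}
 \mu_\phi(\{\pi\})\ll_R h_\pi:=\frac1{N^{d-1}L(1,\pi,\Ad)}
 \ll_R\sum_i\mu_{\phi_i}(\{\pi\})\qquad(\pi\in\mathcal F_N).
\end{equation}

We now turn to the geometric side. Let $\iota:=\diag(-1,1,\ldots,1)$. Its
action on $\mathfrak H$ changes the sign of $u_{12}$.

\begin{lemma}\label{lem:geometric}
Let $N'\geq2$ be an integer. Let $W$ be bounded and compactly supported, and a
finite sum of functions
$\omega(u_{12},y)e(m_2u_{23}+\cdots+m_{d-1}u_{d-1,d})$ with integers
$m_i\geq1$. Suppose that, wherever $W(uy)\ne0$, we have $y_j>1/N'$ for
$2\leq j<d$, and there are no integers $h,k$ with
\begin{equation}\label{eq:arc}
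 1\leq k\leq\frac1{N'y_1},\qquad|ku_{12}-h|\leq\frac1{N'y_2}.
\end{equation}
Then $\|\mathcal P_{N'}W\|^2=\|W\|^2+\langle W\circ\iota,W\rangle\leq2\|W\|^2$.
\end{lemma}

\begin{proof}
Unfolding gives
\begin{align*}
 \|\mathcal P_{N'}W\|^2=\int_{U(\Z)\backslash\mathfrak H}
 \sum_{\gamma\in U(\Z)\backslash\Gamma_0(N')}W(\gamma z)\overline{W(z)}\,dz.
\end{align*}
Suppose that $W(\gamma z)W(z)\neq0$, and that the last row $\mathbf r$ of
$\gamma$ is not $\pm(0,\ldots,0,1)$. Replacing $(z,\gamma)$ by
$(\gamma z,\gamma^{-1})$ if necessary, we may assume that
$\det y(\gamma z)\geq\det y(z)$. Since
$\det y(\gamma z)=|\mathbf ruy|^{-d}\det y$ for $z=uy$, the Euclidean length
$|\mathbf ruy|$ is at most $1$. If $r_j$ is the first nonzero entry of
$\mathbf r$, then $j<d$ and $N'y_j\leq|r_j|y_j\leq1$, so $j=1$. As $d\geq3$,
both $r_1$ and $r_2$ are multiples of $N'$. Writing
$(r_1,r_2)=\pm N'(k,-h)$ with $k\geq1$, we obtain \eqref{eq:arc} from the first
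two coordinates of $\mathbf ruy$. This is a contradiction.

Let $\Gamma^{(j)}\subseteq GL_d(\Z)$ be the group of matrices whose rows
$j,\ldots,d$ are those of an element of $U$. We have shown that only
$\Gamma^{(d)}$ contributes. Suppose that the sum has been restricted to
$\Gamma^{(j)}$, where $j\geq3$. Let $U_j\subseteq U$ be the subgroup whose upper
left block of size $j-1$ is the identity. It is normalized by $\Gamma^{(j)}$,
and each summand of $W$ transforms under $U_j(\R)$ by a character
$\psi_{\mathbf m}$. Integration over $U_j(\Z)\backslash U_j(\R)$ removes
$\gamma$ unless $\psi_{\mathbf m}(\gamma v\gamma^{-1})=\psi_{\mathbf m'}(v)$ on
$U_j(\R)$ for some $\mathbf m,\mathbf m'$. Looking at the $j$th column of $v$,
we find that
\begin{align*}
 m_{j-1}(\gamma_{j-1,1},\ldots,\gamma_{j-1,j-1})=(0,\ldots,0,m'_{j-1}).
\end{align*}
The row of $\gamma$ on the left is primitive, so $\gamma\in\Gamma^{(j-1)}$. By
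induction, only $\Gamma^{(2)}=U(\Z)\cup U(\Z)\iota$ contributes.
\end{proof}

This gives exact orthogonality up to the level, and an inequality beyond it.

\begin{proposition}\label{prop:sieve}
The following statements hold.
\begin{enumerate}
\item[\rm(i)] If $f_1,f_2$ have height at most $c_0N$, then
$\int f_1\overline{f_2}\,d\mu=\E[f_1\overline{f_2}]$.
\item[\rm(ii)] Let $1/c_0\leq K\leq N^{1/3}$ be an integer, and let
$\mathfrak M\subseteq\R/\Z$ be the set of points within $K^2/N$ of a fraction
with denominator at most $K^2$. Let $f=\sum c_\ba s_\ba$ be supported on reduced
$\ba$ with $a_1\leq NK$, $N\nmid a_1$ and $a_2\leq K$. Put
\begin{align*}
 \mathcal E:=\sup_{a_2,\ldots,a_{d-1}}\ \sup_{V\geq1,\ \alpha\in\mathfrak M}
 \Big|\sum_{m\leq V}c_{\diag(ma_2,a_2,\ldots,a_d)}e(m\alpha)\Big|.
\end{align*}
Then
\begin{align*}
 \int|f|^2d\mu\ll\E[|f|^2]+K^{3d+6}\,\frac{\log N}N\,\mathcal E^2.
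\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
If $f$ has height at most $c_0N$, then all $y_j>1/N$ on the support of $W_f$,
so Lemma~\ref{lem:geometric} applies with $N'=N$. The frequencies of $W_f$ in
$u_{12}$ are positive, and hence $\langle W_f\circ\iota,W_f\rangle=0$.
Part~(i) follows from \eqref{eq:parseval} by polarization.

In part~(ii), the support of $W_f$ has $y_1>1/(NK^2)$ and $y_j>1/K^2$ for
$j\geq2$. Write $W_f=W'+W''$, where $W':=W_f\mathbf 1_{\mathfrak M}(u_{12})$.
For $N'=N$, the condition \eqref{eq:arc} implies that $u_{12}\in\mathfrak M$.
Therefore
\begin{align*}
 \|\mathcal P_NW''\|^2\leq2\|W''\|^2\leq2\E[|f|^2].
\end{align*}
For $N'=NK^2$, the condition \eqref{eq:arc} never holds. Now $\mathcal P_NW'$
is the sum of the translates of $\mathcal P_{N'}W'$ by the cosets in
$\Gamma_0(N')\backslash\Gamma_0(N)$, of which there are at most $K^{2d}$. By the
Cauchy--Schwarz inequality,
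\begin{align*}
 \|\mathcal P_NW'\|^2\leq K^{2d}\|\mathcal P_{N'}W'\|^2\leq2K^{2d}\|W'\|^2.
\end{align*}
Integrating over the entries of $u$ other than $u_{12}$, we obtain
\begin{align*}
 \|W'\|^2=\sum_{a_2,\ldots,a_{d-1}}\int\!\!\int_{\mathfrak M}
 \Big|\sum_{a_1}\overline{c_\ba}\,\phi(\ba y)e(\alpha a_1/a_2)\Big|^2
 d\alpha\,d^\times y.
\end{align*}
The inner sum is $O(\mathcal E)$ by partial summation. There are at most $K^d$
tuples, each involves a set of $y$ of measure $O(\log N)$, and $\mathfrak M$ has
measure $O(K^6/N)$.
\end{proof}

In particular, $\mu$ is a probability measure for $N\geq1/c_0$. We next show
that the continuous spectrum carries little of the second moment.

\begin{lemma}\label{lem:eisenstein}
There is $\delta_1=\delta_1(d)>0$ such that, if $x\geq1$ and $x/N$ is
sufficiently small, then
\begin{align*}
 \int_{\rm Eis}|S(x)|^2d\mu\ll x(x/N)^{\delta_1}.
\end{align*}
\end{lemma}

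\begin{proof}
Let $\pi$ be noncuspidal. Its conductor divides the prime $N$, so one of the
cuspidal representations inducing it is unramified at every prime. The central
character of that representation is $|\cdot|^{it_\pi}$ for some real $t_\pi$,
and $t_\pi^2\ll1+\Lambda_\pi$ by (a). Consequently, the Hecke polynomial
\begin{align*}
 A_p(t):=\prod_{\varnothing\ne I\subsetneq\{1,\ldots,d\}}
 \Big|1-p^{it}\prod_{j\in I}\alpha_j(p)\Big|^2
\end{align*}
vanishes at $\pi$ when $t=t_\pi$, for every $p\neq N$. On the other hand,
$\E[A_p(t)]$ is a fixed trigonometric polynomial in $p^{it}$. It is everywhere
positive, because the law of each product $\prod_{j\in I}\alpha_j(p)$ has no
atoms.

For $2\leq P<N$, let $\Xi(t)$ be the average of $1-A_p(t)/\E[A_p(t)]$ over the
primes $p\leq P$, and put
\begin{align*}
 \Phi:=\int_{-\sqrt P}^{\sqrt P}\big(2\Xi(t)^2+\Xi'(t)^2\big)dt
 \geq\sup_{|t|\leq\sqrt P}\Xi(t)^2.
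\end{align*}
Then $\Phi\geq0$ everywhere, and $\Phi(\pi)\geq1$ if $\pi$ is noncuspidal with
$|t_\pi|\leq\sqrt P$. In the model, $\Xi(t)$ and $\Xi'(t)/\log P$ are averages
of independent, centered and bounded random variables. Their fourth moments
give $\|\Phi\|_2\ll P^{-1/2}(\log P)^3$.

The height of $\Phi$ is at most $P^C$ for some $C=C(d)\geq1$, and we take
$P=(N/x)^{1/(2C)}$. Then $S(x)\Phi$ has height at most $\sqrt{xN}\leq c_0N$.
Proposition~\ref{prop:sieve}(i) and \eqref{eq:conditional} give
\begin{align*}
 \int|S(x)|^2\Phi\,d\mu=\E[|S(x)|^2\Phi]\ll xP^{-1/3}.
\end{align*}
The representations with $|t_\pi|>\sqrt P$ contribute
$\ll P^{-2}\int|S(x)|^2(1+\Lambda_\pi)^2d\mu\ll xP^{-2}$, by (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Upper bound}

We state the upper bound in a form which also serves for
Theorem~\ref{thm:liouville}. Fix $\varepsilon\in\{\pm1\}$. For a monotone
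function $w:[0,1]\to[0,1]$, put
\begin{align*}
 S_w:=\sum_{m\leq x,\ N\nmid m}\varepsilon^{\Omega(m)}w(m/x)\lambda(m).
\end{align*}

\begin{proposition}\label{prop:upper}
Let $L$ be any sufficiently large number with $L\leq\min\{x,\sqrt N\}$. Suppose
that
\begin{equation}\label{eq:hypothesis}
 \int|S_w\Theta|^2d\mu\ll\E[|S_w\Theta|^2]+\frac xL\,\E[|\Theta|^2]
\end{equation}
for every such $w$ and every Hecke polynomial $\Theta$ of height at most
$\sqrt L$. Then, uniformly for $0\leq q\leq1$, we have
$\int|S_1|^{2q}d\mu\ll(x/D_q(L))^q$.
\end{proposition}

\begin{proof}
Take $n=\lfloor\frac1{100}\log\log L\rfloor$ and
$D=1+(1-q)\sqrt n\asymp D_q(L)$. Form $F$ and $Y=Y_n$ from the parameters
$\varepsilon\al(p)$. Let $w$ equal $1$ on $[0,1-1/H]$ and decrease linearly to
$w(1)=0$. By \eqref{eq:hypothesis}, we have $\int|S_{1-w}|^2d\mu\ll x/H$, so it
suffices to treat $S_w$.

We first work in the model. The Mellin transform of $w$ satisfies
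\begin{align*}
 |\widetilde w(1/2+it)|^2(1+t^2/H^2)\ll(1+t^2)^{-1}.
\end{align*}
Factoring each $m$ into a smooth part and a rough part gives
\begin{align*}
 \E_{>P}[|S_w|^2]\leq\sum_r\frac xr
 \Big|\frac1{2\pi}\int_\R F(t)\widetilde w(1/2+it)(x/r)^{it}dt\Big|^2.
\end{align*}
The expectation of the term $r=1$ is at most the number of smooth integers up
to $x$. By Rankin's trick, this is $\ll Hx^{1-1/H}\ll x/H$. By
\eqref{eq:rough-dual} with $h=H$ and \eqref{eq:basic}, the other terms
contribute $O(x\mathcal Z_0)$, where
\begin{align*}
 \mathcal Z_0:=\frac1H\int_\R\frac{e^{Y(t)}}{1+t^2}\,dt.
\end{align*}
With $t_j:=j/H^3$, we discretize this integral as
\begin{align*}
 \mathcal Z:=\frac1H\sum_{|j|\leq H^4}e^{Y(t_j)}
 \int_{t_j}^{t_{j+1}}\frac{dt}{1+t^2}.
\end{align*}
We have $\|Y(t)-Y(t')\|_2\ll H|t-t'|$, $\|e^{Y(t)}\|_2\ll H^2$ and
$\E[e^{Y(t)}]\ll H$. Hence $\E[|\mathcal Z_0-\mathcal Z|]\ll1/H$. Together with
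\eqref{eq:leung}, this gives $\E[\mathcal Z]\ll1$ and
$\E[\mathcal Z^q]\ll D^{-q}$. Now put
\begin{align*}
 V:=\frac1D+\Big(\frac1{\mathcal Z}+\frac1H\Big)^{-1}.
\end{align*}
Then $\E[V^q]\ll D^{-q}$. Separating the cases $\mathcal Z\leq H$ and
$\mathcal Z>H$, we have $\mathcal ZV^{q-1}\ll V^q+\mathcal ZH^{q-1}$. Since
$H^{q-1}\leq1/D$ and $V^{q-1}\leq D$, it follows that
\begin{equation}\label{eq:weighted}
 \E[|S_w|^2V^{q-1}]\ll x\,\E[\mathcal ZV^{q-1}]+xD/H\ll xD^{-q}.
\end{equation}

To pass to $\mu$, regard $V$ as a function of the $O(H^4)$ variables $Y(t_j)$.
If these are complex with imaginary parts at most $1/2$ in size, then
$|\arg\mathcal Z|\leq1/2$, and so $\Re V\geq1/D$ and $|V|\leq2H$. We may
therefore apply Lemma~\ref{lem:approx} to $V^{(q-1)/2}/(2H)$ and $V^q/(2H)$,
with $\sigma\ll\sqrt n$ and $K\asymp H^{50}$. This produces real Hecke
polynomials of height at most $P^{2K}\leq\sqrt L$ such that
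\begin{align*}
 |V^{(q-1)/2}-Q_1|\leq E_1,\qquad|V^q-Q_2|\leq E_2,\qquad\|E_i\|_{16}\leq1/H.
\end{align*}
The first two inequalities hold for all values of the parameters, whether
tempered or not. Proposition~\ref{prop:sieve}(i) gives
$\int V^qd\mu\leq\E[Q_2+E_2]\ll D^{-q}$. Applying \eqref{eq:hypothesis} with
$\Theta=Q_1$ and $\Theta=E_1$, and then \eqref{eq:weighted} and
\eqref{eq:conditional}, we obtain
\begin{align*}
 \int|S_w|^2V^{q-1}d\mu\ll\E[|S_w|^2V^{q-1}]+\E[|S_w|^2E_1^2]+\frac{xH^2}L
 \ll xD^{-q}.
\end{align*}
H\"older's inequality now yields
\begin{align*}
 \int|S_w|^{2q}d\mu\leq\Big(\int|S_w|^2V^{q-1}d\mu\Big)^q
 \Big(\int V^qd\mu\Big)^{1-q}\ll(x/D)^q,
\end{align*}
as required.
\end{proof}

Until the end of Section~\ref{sec:lower}, let $1\leq x\leq cN$ and
$L=\min\{x,N/x\}$, where $c$ is sufficiently small. If $L$ is large, then
$S_w\Theta$ has height at most $x\sqrt L\leq N/\sqrt L\leq c_0N$, so
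\eqref{eq:hypothesis} follows from Proposition~\ref{prop:sieve}(i). If $L$ is
bounded, we use the identity $\int|S(x)|^2d\mu=\lfloor x\rfloor$ instead. In
both cases,
\begin{equation}\label{eq:upper}
 \int|S(x)|^{2q}d\mu\ll(x/D_q(L))^q\qquad(0\leq q\leq1).
\end{equation}
By \eqref{eq:weights}, the same bound holds for
$\sum_{\pi\in\mathcal F_N}h_\pi|S(x)|^{2q}$, with a constant depending on $R$.
We verify that $\sum_\pi h_\pi\asymp_R1$ at the end of
Section~\ref{sec:lower}.

\section{The barrier estimates}

In this section $L$ is large and $3/4\leq q\leq1$. Put
\begin{align*}
 \ell:=\log\log L,\qquad n:=\lfloor\ell-\ell^{1/5}\rfloor,\qquad
 a:=\min\Big\{\sqrt n,\frac1{1-q}\Big\},\qquad D:=\frac{\sqrt n}a\asymp D_q(L).
\end{align*}
Let $g_k:=\epsilon k^{1/4}$ for a small absolute constant $\epsilon>0$. With
$v_0:=0$, define
\begin{align*}
 G(v_1,\ldots,v_n):=\Big(1+\sum_{k=0}^ne^{v_k-2k-a+g_k}\Big)^{-1},\qquad
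 G_t:=G(Y_1(t),\ldots,Y_n(t)).
\end{align*}
This is an analytic version of the barriers in \cite{HarperLow,HarperLower}.

\begin{lemma}\label{lem:barrier}
Uniformly for $t\in\R$, we have $\E[G_t|F(t)|^2]\asymp H/D$, and
\begin{align*}
 \E[G_t^2|F(t)|^4]\ll e^{a-g_n}H^3,\qquad
 \E\Big[\Big(\int_t^{t+1}G_u|F(u)|^2du\Big)^2\Big]\ll\frac{e^aH^2}n.
\end{align*}
\end{lemma}

\begin{proof}
Let $|t-t'|\leq1$ and $j:=\min\{n,\lfloor\log(1/|t-t'|)\rfloor\}$, with $j=n$
if $t=t'$. Let $Z,Z'$ be two random walks started at $0$, with centered Gaussian
steps of variance $2$. We take their first $j$ steps to coincide and all other
steps to be independent. We claim that
\begin{equation}\label{eq:replace}
 \E[\Psi(Y(t),Y(t'))]\asymp\E[\Psi(Z,Z')]
\end{equation}
for every positive function $\Psi$ whose partial derivatives of order at most
three, with respect to the $2n$ steps, are $O(\Psi)$.

To see this, replace the pairs $(\xi_p(t),\xi_p(t'))$ one at a time by centered
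Gaussian vectors with the same covariance. After averaging over the other
primes, $\Psi$ becomes a function $\psi$ on $\R^2$ with the same derivative
bounds. In particular, $\psi(v)=\psi(0)e^{O(|v|)}$. The expectations of $\psi$
before and after the replacement are both $\asymp\psi(0)$, and by Taylor's
theorem they differ by $O(p^{-3/2}\psi(0))$. Their ratio is therefore
$\exp(O(p^{-3/2}))$, and the product of all these ratios is $\asymp1$.

Next, the prime number theorem gives, for $|h|\leq1$,
\begin{align*}
 \sum_{e^{k-1}<\log p\leq e^k}\frac{\cos(h\log p)}p
 =\int_{e^{k-1}}^{e^k}\cos(hv)\frac{dv}v+O(e^{-k}).
\end{align*}
The integral is both $1+O(|h|e^k)$ and $O(1/(|h|e^k))$. By
\eqref{eq:covariance}, the covariance matrix of the $k$th pair of steps differs
from that for $(Z,Z')$ by $O(e^{-k}+e^{-|k-j|})$. Interpolate linearly between
the two covariances. By Gaussian integration by parts, the logarithmic
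derivative of the expectation of $\Psi$ is
$O(\sum_k(e^{-k}+e^{-|k-j|}))=O(1)$. This proves \eqref{eq:replace}.

The functions $e^{v_n}G(v)$ and $e^{v_n+v_n'}G(v)G(v')$ satisfy the derivative
condition. In view of \eqref{eq:basic}, it remains to treat the Gaussian walks.
Write $Z_m^*:=\max_{0\leq k\leq m}Z_k$. The classical ballot estimate
$\PP(Z_m^*\leq u)\ll(1+u)/\sqrt{m+1}$, for $u\geq0$, implies that
\begin{equation}\label{eq:ballot}
 \E[\min\{1,e^{u-Z_m^*}\}]\ll\frac{\min\{1+|u|,e^{u/2}\}}{\sqrt{m+1}}
 \qquad(u\in\R).
\end{equation}
Tilting by $e^{Z_n}/H$ adds $2$ to the mean of each step, so
\begin{equation}\label{eq:tilt}
 \E[e^{Z_n}G(Z)]=H\,\E\Big[\Big(1+\sum_{k=0}^ne^{Z_k-a+g_k}\Big)^{-1}\Big].
\end{equation}
By \eqref{eq:ballot}, this is $O(Ha/\sqrt n)$.

For the reverse inequality, put $X_k:=a-Z_k-2g_k$, and let $\varsigma$ be the
first $k$ with $X_k<0$. Then $\PP(\varsigma>k)\ll a/\sqrt{k+1}$. If $\epsilon$
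is small enough, optional stopping gives
\begin{gather*}
 \E[X_n\mathbf 1_{\varsigma>n}]\geq\E[X_{n\wedge\varsigma}]
 =a-2\sum_{k<n}(g_{k+1}-g_k)\PP(\varsigma>k)\geq a/2,\\
 \E[X_n^2\mathbf 1_{\varsigma>n}]\leq\E[(a-Z_{n\wedge\varsigma})^2]
 =a^2+2\sum_{k<n}\PP(\varsigma>k)\ll a\sqrt n.
\end{gather*}
The Cauchy--Schwarz inequality yields $\PP(\varsigma>n)\gg a/\sqrt n$. On this
event the sum in \eqref{eq:tilt} is at most $\sum_ke^{-g_k}\ll1$. This proves
the first assertion.

For two points, condition on the first $j$ steps and tilt the two independent
continuations. Apply \eqref{eq:ballot} to each of them with $m=n-j$ and
$u=2j+a-g_j-Z_j$. We obtain
\begin{align*}
 \E[e^{Z_n+Z_n'}G(Z)G(Z')]
 \ll\frac{e^{2(n-j)}}{n-j+1}\E[e^{2Z_j}e^{2j+a-g_j-Z_j}]
 =\frac{H^2e^{j+a-g_j}}{n-j+1}.
\end{align*}
The case $j=n$ is the second assertion. The pairs $(t,t')$ in a unit square
with a given $j$ have measure $O(e^{-j})$, and
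$\sum_{j\leq n}e^{-g_j}/(n-j+1)\ll1/n$. This proves the third.
\end{proof}

Apply Lemma~\ref{lem:approx} to $G$ with $K=2n^{20}$, and let $Q_t$ be the
resulting polynomial in $Y_1(t),\ldots,Y_n(t)$. Then
$\|Q_t-G_t\|_{16}\leq e^{-n^5}$, while every fixed moment of $F(t)$ is
$e^{O(n)}$. Since $0\leq G\leq1$, H\"older's inequality and
Lemma~\ref{lem:barrier} give
\begin{equation}\label{eq:Q}
\begin{gathered}
 \E[Q_t|F(t)|^2]\gg H/D,\qquad\|Q_tF(t)\|_2^2\ll H/D,\\
 \|Q_tF(t)\|_4^4\ll e^{a-g_n}H^3,\qquad
 \Big\|\int_t^{t+1}|Q_uF(u)|^2du\Big\|_2^2\ll e^aH^2/n.
\end{gathered}
\end{equation}
Put $M:=P^{2K}=L^{o(1)}$. We may expand $Q_t=\sum_\beta\Theta_\beta\beta^{it}$,
where $\beta$ runs over the ratios of positive integers up to $M$, and each
$\Theta_\beta$ is a Hecke polynomial of height at most $M$. As $\Theta_\beta$
is the mean value of $Q_t\beta^{-it}$ over $t\in\R$, we have
$\|\Theta_\beta\|_4\ll1$.

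Call a real function $\kappa$ \textit{admissible} if
$\kappa(t)=\int_0^\infty w(v)v^{it}dv/v$ for some $w\in C_c^\infty(0,\infty)$.
The square of an admissible function is admissible. For $X>0$, define
\begin{align*}
 \Sigma(X):=\sum_m\frac{\lambda(m)}{\sqrt m}w\Big(\frac mX\Big),\qquad
 T_\kappa(X):=\sum_\beta\Theta_\beta\,\Sigma(\beta X).
\end{align*}
Thus $T_\kappa(X)$ is a Hecke polynomial of height $O(XM^2)$.

\begin{proposition}\label{prop:model}
Let $\kappa$ be a fixed admissible function.
\begin{enumerate}
\item[\rm(i)] If $X\geq\sqrt L$, then $\|T_\kappa(X)\|_2^2\ll1/D$.
\item[\rm(ii)] If $\sqrt L\leq X\leq L^2$, then
$\|T_\kappa(X)\|_4^4\ll e^a/n$. For all $0<X\leq L^2$, we have
$\|T_\kappa(X)\|_4\ll H^{O(1)}$.
\item[\rm(iii)] If $\kappa\geq0$ is not identically zero, then
$\Re\E[S(x)\overline{T_\kappa(x)}]\gg\sqrt x/D$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the model, we have
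\begin{align*}
 T_\kappa(X)=\sum_r\frac{\lambda(r)}{\sqrt r}B(X/r),\qquad
 B(v):=\int_\R b(t)v^{it}dt,\qquad b(t):=\frac{Q_tF(t)\kappa(t)}{2\pi}.
\end{align*}
The function $B$ depends only on the primes up to $P$, and it vanishes for
$v\leq1/L$.

Consider first the term $r=1$. We always have $\|B(X)\|_6\ll H^{O(1)}$. If
$X\geq\sqrt L$, then the terms $m\leq L^{1/4}$ of the Dirichlet series of $F$
do not contribute to $B(X)$, by the support of $w$. By \eqref{eq:hankel} and
Rankin's trick, the rest of the series has $L^4$ norm $O(HL^{-1/(8H)})$. Since
$(\log L)/H\geq\exp(n^{1/5})$, we obtain
\begin{align*}
 \|B(X)\|_2\ll e^{-n^2},\qquad
 \|B(X)\|_4^4\leq\|B(X)\|_2\|B(X)\|_6^3\ll e^{-n}\qquad(X\geq\sqrt L).
\end{align*}
For the other terms, \eqref{eq:rough-dual} gives
\begin{align*}
 \sum_{r>1}\frac{|B(X/r)|^2}r\ll I:=\frac1H\int_\R|b(t)|^2(1+t^2)\,dt.
\end{align*}
Splitting the integral into unit intervals and using \eqref{eq:Q}, we find that
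$\E[I]\ll1/D$ and $\E[I^2]\ll e^a/n$. Part~(i) follows by orthonormality.

By \eqref{eq:hankel}, the conditional moment $\E_{>P}[|T_\kappa(X)|^4]$ is the
fourth power of the $\mathcal S_4$ norm of the matrix
$(B(X/rr')/\sqrt{rr'})_{r,r'\leq L^3}$. Its first row and its first column each
have norm $O(|B(X)|+\sqrt I)$. To bound the rest, consider the linear map
\begin{align*}
 \mathcal A(\psi):=\Big(\int_\R\psi(t)(rr')^{-1/2-it}\frac{dt}{1+t^2}
 \Big)_{1<r,r'\leq L^3}.
\end{align*}
By \eqref{eq:rough} and the Cauchy--Schwarz inequality, it has norm $O(1/H)$
from $L^\infty(\R)$ to $\mathcal S_\infty$. Since $\mathcal A(\psi)$ is an
integral of matrices of rank one, the norm from $L^1(\R)$ to $\mathcal S_1$ is
at most $\sum_{1<r\leq L^3}1/r\ll(\log L)/H$. Complex interpolation gives
\begin{align*}
 \|\mathcal A(\psi)\|_{\mathcal S_4}^4\ll\frac{\log L}{H^4}\int_\R|\psi(t)|^4dt.
\end{align*}
Taking $\psi(t)=b(t)X^{it}(1+t^2)$ and using \eqref{eq:Q}, we conclude that
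\begin{align*}
 \|T_\kappa(X)\|_4^4\ll\|B(X)\|_4^4+\frac{e^a}n+e^{\ell-n+a-g_n}.
\end{align*}
As $\ell-n\ll n^{1/5}$ and $g_n=\epsilon n^{1/4}$, this proves part~(ii).

For part~(iii), put $c_m(t):=\E[\lambda(m)Q_t\overline{F(t)}]$ for smooth $m$.
Bessel's inequality gives $\sum_m|c_m(t)|^2\ll H$, and orthonormality gives
\begin{align*}
 \E[S(x)\overline{T_\kappa(x)}]=\frac1{2\pi}\int_\R\kappa(t)x^{-it}
 \sum_{m\text{ smooth}}c_m(t)\sum_{r\leq x/m}r^{-1/2+it}\,dt.
\end{align*}
Let $\Pi:=\prod_{p\leq P}(1-1/p)\asymp1/H$. The number of rough integers up to
$v$ is $\Pi v+O(v^{1-1/(2H)})$. This is trivial for $0<v\leq P^2$, and otherwise
follows from the fundamental lemma of the sieve \cite[Chapter~6]{IK} with level
$\sqrt v$. By partial summation,
\begin{align*}
 \sum_{r\leq v}r^{-1/2+it}=\frac{\Pi v^{1/2+it}}{1/2+it}
 +O\big((1+|t|)v^{1/2-1/(2H)}\big)\qquad(v>0).
\end{align*}
We sum the errors by the Cauchy--Schwarz inequality, using
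$\sum_{m\text{ smooth}}m^{-1+1/H}\ll H$. This gives
\begin{align*}
 \E[S(x)\overline{T_\kappa(x)}]=\frac{\Pi\sqrt x}{2\pi}
 \int_\R\frac{\kappa(t)}{1/2+it}\,\E[Q_t|F(t)|^2]\,dt+O(Hx^{1/2-1/(2H)}).
\end{align*}
The error is $O(\sqrt xe^{-n})$, because $x\geq L$. The real part of
$1/(1/2+it)$ is positive, so the claim follows from \eqref{eq:Q}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Lower bound}\label{sec:lower}

We keep the notation of the previous section. Fix a nonzero admissible
$\kappa$, write $T:=T_{\kappa^2}$, and let $\eta>0$ be sufficiently small in
terms of $d$. Our first lemma deals with lengths close to $\sqrt N$.

\begin{lemma}\label{lem:determinant}
Let $N^{1/2-\eta}\leq x\leq N^{1/2+2\eta}$ and $\rho:=N^{3\eta}$. Then
$f:=T(x)^2-T(\rho x)T(x/\rho)$ satisfies
\begin{align*}
 \int|f|^2d\mu\ll\E[|f|^2]+N^{-1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $w$ and $\Sigma$ be those attached to $\kappa^2$, and expand each product
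$\Theta_\beta\Theta_{\beta'}$ in the basis $s_\ba$. Then $f$ is a linear
combination, with coefficients of total size $N^{o(1)}$, of the polynomials
\begin{equation}\label{eq:determinant}
 s_\ba\big(\Sigma(X)\Sigma(X')-\Sigma(\rho X)\Sigma(X'/\rho)\big),
\end{equation}
where $\ba$ is reduced, $a_1\leq N^\eta$, and
$N^{1/2-2\eta}\leq X,X'\leq N^{1/2+3\eta}$. The prime $N$ is not involved.

Apply \eqref{eq:pieri} twice to $s_\ba\lambda(m)\lambda(m')$, passing from $\ba$
to $\ba'$ and then to $\bb$. Fix the entries $a_i',b_i$ with $i\geq2$. Apart from
$b_2$, they all divide $a_1$. Put
\begin{align*}
 j:=\prod_{i\geq2}\frac{a_i'}{a_i},\qquad
 j':=\prod_{i\geq2}\frac{b_i}{a_i'},\qquad
 j'':=\frac{jb_2}{(a_1,b_2)},\qquad l:=\frac{a_1}{(a_1,b_2)}.
\end{align*}
The determinant conditions give $a_1'=a_1m/j$ and $b_1=a_1mm'/(jj')$. The
remaining conditions are $a_1\mid a_1'$, $b_2\mid a_1'$ and $a_1'\mid b_1$. They
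say exactly that
\begin{align*}
 m=j''v,\qquad m'=j'v'
\end{align*}
for positive integers $v,v'$, and in that case $b_1/b_2=lvv'$.

Since $mm'\ll N^{1+6\eta}$ and $j'\geq b_2/a_1$, we have both
$b_1\ll N^{1+7\eta}$ and $b_1\ll N^{1+8\eta}/b_2$. Put
$K:=\lceil N^{9\eta}\rceil$, and write $f=f_1+f_2$, where $f_1$ contains the
$s_\bb$ with $b_2/b_d\leq K$. The two parts are orthogonal in the model. The
height of $f_2$ is $O(N^{1-\eta})$, so Proposition~\ref{prop:sieve}(i) applies
to it. Proposition~\ref{prop:sieve}(ii) applies to $f_1$, and it suffices to
show that $\mathcal E\ll N^{O(\eta)}$.

For each $\ba$ there are $N^{O(\eta)}$ choices of the fixed entries. For each
choice, the first product in \eqref{eq:determinant} contributes to the
exponential sum the quantity
\begin{align*}
 \sum_{lvv'\leq V}\frac{w(j''v/X)\,w(j'v'/X')}{\sqrt{j'j''vv'}}\,
 e(\vartheta lvv')\,e\Big(\frac{hlvv'}k\Big),
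\end{align*}
where $\alpha=h/k+\vartheta$ with $k\leq K^2$ and $|\vartheta|\leq K^2/N$. Split
$v$ and $v'$ into residue classes modulo $k$, so that the last factor is
constant. The rest of the summand, including the cutoff, is supported on
$v,v'=N^{1/2+O(\eta)}$. Its total variation in either variable is at most
$N^{-1/2+O(\eta)}$. Replacing the two sums by integrals, one after the other,
therefore costs $N^{O(\eta)}$.

The resulting integrand is $w(j''v/X)w(j'v'/X')$ times a function of $vv'$. The
substitution $(v,v')\mapsto(\rho v,v'/\rho)$ shows that the integral does not
change when $(X,X')$ is replaced by $(\rho X,X'/\rho)$. The main terms from the
two products in \eqref{eq:determinant} thus cancel, and
$\mathcal E\ll N^{O(\eta)}$.
\end{proof}

We can now bound the cuspidal fourth moment at every length.

\begin{proposition}\label{prop:fourth}
If $L$ is sufficiently large, then $\int_{\rm cusp}|T(x)|^4d\mu\ll e^a/n$.
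\end{proposition}

\begin{proof}
\textit{Short sums.} If $X\leq N^{1/2-\eta}$, then $T(X)^2$ and $T_\kappa(X)^2$
have height $O(X^2M^4)$, which is at most $c_0N$. By
Proposition~\ref{prop:sieve}(i), the bounds of Proposition~\ref{prop:model}(ii)
then hold for $\mu$, and also for the measures in (b). This settles the case
$x\leq N^{1/2-\eta}$, in which $L=x$.

\smallskip
\textit{Long sums.} We claim that
\begin{equation}\label{eq:long}
 \int_{\rm cusp}|T(X)|^4d\mu\ll\frac{e^a}n\qquad\text{if }
 X\geq N^{1/2+2\eta}\text{ and }L^{3/4}\leq N/X\leq L.
\end{equation}
This includes the case $X=x\geq N^{1/2+2\eta}$. Let $\pi$ be cuspidal of
conductor $N_\pi\in\{1,N\}$. For all $m$, including the multiples of $N$, we
read $\lambda(m)$ as $\lambda_\pi(m)$. Since $L(s,\pi)$ is entire, Mellin
inversion gives
\begin{align*}
 T(X)=\frac1{2\pi}\int_\R Q_tL(1/2+it,\pi)X^{it}\kappa(t)^2dt,
\end{align*}
and similarly for $T_\kappa$. The functional equation states that
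\begin{align*}
 \overline{L(1/2+it,\pi)}=\varepsilon_\pi N_\pi^{it}\gamma_\pi(it)L(1/2+it,\pi),
 \qquad
 \gamma_\pi(s):=\prod_{j=1}^d
 \frac{\Gamma_\R(1/2+s+\nu_j)}{\Gamma_\R(1/2-s-\nu_j)},
\end{align*}
where $|\varepsilon_\pi|=1$. As $Q_t$ and $\kappa$ are real, it follows that
\begin{equation}\label{eq:dual}
 \overline{T(X)}=\varepsilon_\pi\int_0^\infty\omega_\pi(v)
 T_\kappa\Big(\frac{vN_\pi}X\Big)\frac{dv}v,\qquad
 \omega_\pi(v):=\frac1{2\pi}\int_\R\gamma_\pi(it)\kappa(t)v^{-it}dt.
\end{equation}
Put $\delta_2:=(1/2-\theta)/2$. By (a), the function $\gamma_\pi$ is holomorphic
in $\Re s\geq-\delta_2$. Moving the contour and using Stirling's formula, we
obtain, for every $A>0$ and some integer $C_A$,
\begin{align*}
 \omega_\pi(v)\ll_A(1+\Lambda_\pi)^{C_A}\min\{v^{\delta_2},v^{-A}\}.
\end{align*}
By (a) again, we have the trivial bound $T_\kappa(X')\ll(M+X')^{O(1)}$.
Moreover, $T_\kappa(X')=0$ unless $X'\gg1/M$.

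Fix $A$ sufficiently large in terms of $d$ and $\eta$. Then the range
$v>L^\eta$ contributes $O((1+\Lambda_\pi)^{C_A}/L)$ to \eqref{eq:dual}. If
$N_\pi=1$, no other range contributes. For $N_\pi=N$ and $v\leq L^\eta$, the
dual length $vN/X$ is at most $\min\{L^2,N^{1/2-\eta}\}$, and it is at least
$\sqrt L$ when $v\geq L^{-1/4}$. We apply Minkowski's inequality, and then the
bounds for short sums with the measure $(1+\Lambda_\pi)^{4C_A}\mu$. This gives
\begin{align*}
 \Big(\int_{\rm cusp}|T(X)|^4d\mu\Big)^{1/4}
 \ll\Big(\frac{e^a}n\Big)^{1/4}+L^{-\delta_2/4}H^{O(1)}+\frac1L,
\end{align*}
which proves \eqref{eq:long}.

\smallskip
\textit{The middle range.} Let $x,\rho,f$ be as in Lemma~\ref{lem:determinant},
so that $N^{1/2-2\eta}\leq L\leq N^{1/2}$. The three lengths $x$, $\rho x$ and
$x/\rho$ lie in $[\sqrt L,L^2]$. Hence $\E[|f|^2]\ll e^a/n$ by
Proposition~\ref{prop:model}(ii), and $\int|f|^2d\mu\ll e^a/n$ by
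Lemma~\ref{lem:determinant}. The length $x/\rho$ is short, while $\rho x$
satisfies the conditions in \eqref{eq:long}. It remains to integrate the
inequality
\begin{align*}
 |T(x)|^4\leq2|f|^2+|T(\rho x)|^4+|T(x/\rho)|^4
\end{align*}
over the cuspidal spectrum.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Fix one test function $\phi$, independently of $R$, and let $3/4\leq q\leq1$.
We first show that
\begin{equation}\label{eq:lower}
 \int_{\rm cusp}|S(x)|^{2q}d\mu\gg(x/D_q(L))^q.
\end{equation}
Suppose that $L\geq L_0$, where $L_0$ is a large constant. The height of $T(x)$
is $O(NM^2/L)$, which is at most $c_0N$. Propositions~\ref{prop:sieve}(i) and
\ref{prop:model} therefore give
\begin{align*}
 \int|T(x)|^2d\mu\ll\frac1D,\qquad
 \Re\int S(x)\overline{T(x)}\,d\mu\gg\frac{\sqrt x}D.
\end{align*}
By Lemma~\ref{lem:eisenstein} and the Cauchy--Schwarz inequality, the Eisenstein
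series contribute $O(\sqrt xL^{-\delta_1/2})$ to the second integral. Thus
$\int_{\rm cusp}|S(x)T(x)|\,d\mu\gg\sqrt x/D$. Let $k:=2q/(2q-1)\in[2,3]$ be the
exponent conjugate to $2q$, and note that $a(k/2-1)\leq2a(1-q)\leq2$. Since
$n\geq D^2$, interpolation between the second and fourth moments gives
\begin{align*}
 \int_{\rm cusp}|T(x)|^kd\mu\ll D^{-(2-k/2)}(e^aD^{-2})^{k/2-1}\ll D^{-k/2}.
\end{align*}
Now \eqref{eq:lower} follows from H\"older's inequality. If $L<L_0$, then $x=L$,
provided that $c\leq1/L_0$. In this case $S(x)\ll1$ by (a), while
$\int_{\rm cusp}|S(x)|^2d\mu\geq1/2$ by Lemma~\ref{lem:eisenstein}. So
\eqref{eq:lower} holds again.

Next we pass to $\mathcal F_N$. Applying \eqref{eq:upper} to the measure
$(1+\Lambda_\pi)^2\mu$ shows that the forms with $\Lambda_\pi>R$ contribute
$O(R^{-2}(x/D_q(L))^q)$ to \eqref{eq:lower}. They can be removed once $R$ is
large in terms of $d$.

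There are finitely many cuspidal $\pi$ of conductor $1$ with
$\Lambda_\pi\leq R$. For each of them, Rankin--Selberg theory gives
$\sum_{\det\ba\leq X}|s_\ba(\pi)|^2\asymp_\pi X$, where the sum is over reduced
$\ba$. Hence $S(x)\ll_\pi x$. Proposition~\ref{prop:sieve}(i), applied to the
polynomial $\sum_{\det\ba\leq c_0N}\overline{s_\ba(\pi)}s_\ba$, shows also that
$\mu(\{\pi\})\ll_\pi1/N$. These forms therefore contribute $O_R(x^q\cdot x/N)$.
As $(x/N)D_q(L)\leq(x/N)D_0(N/x)$, they too can be removed if $c$ is small in
terms of $d$ and $R$.

By \eqref{eq:weights} and \eqref{eq:upper}, we have now proved that
\begin{align*}
 \sum_{\pi\in\mathcal F_N}h_\pi|S(x)|^{2q}\asymp_R(x/D_q(L))^q
 \qquad(3/4\leq q\leq1),
\end{align*}
and that the upper bound holds for all $0\leq q\leq1$. The case $x=1$ shows that
$\sum_\pi h_\pi\asymp_R1$, so the same estimates hold for $\E^h$. Finally, for
$0\leq q<3/4$, H\"older's inequality gives
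\begin{align*}
 \E^h[|S(x)|^{2q}]\geq
 \frac{\E^h[|S(x)|^{3/2}]^{7-8q}}{\E^h[|S(x)|^{7/4}]^{6-8q}}
 \gg_R\Big(\frac x{D_0(L)}\Big)^q.
\end{align*}
Since $D_q(L)\asymp D_0(L)$ for $q\leq7/8$, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:liouville}}

Take $\varepsilon=-1$ in the definition of $S_w$. We verify
\eqref{eq:hypothesis}, and then apply Proposition~\ref{prop:upper} and
\eqref{eq:weights}. For bounded $x$ the theorem is trivial. For large
$x\leq\sqrt N$, Proposition~\ref{prop:sieve}(i) gives \eqref{eq:hypothesis} with
$L=x$. So let $x>\sqrt N$, and choose
\begin{align*}
 (L,K):=\begin{cases}
 (\log N,\lceil(\log N)^{A+1}\rceil)&\text{in part (i)},\\
 (N^\delta,\lceil N^{2\delta}\rceil)&\text{in part (ii)}.
 \end{cases}
\end{align*}
Let $\Theta$ have height at most $\sqrt L$. By \eqref{eq:pieri}, the polynomial
$S_w\Theta$ satisfies the conditions of Proposition~\ref{prop:sieve}(ii). The
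coefficients of $\Theta$ have total size at most $K^d\|\Theta\|_2$.

Fix a term $s_\ba$ of $\Theta$, and fix the entries $b_2,\ldots,b_d$ in
\eqref{eq:pieri}; there are at most $K^d$ choices for these entries. Then $m$
runs over the multiples $jv$ of $j:=\prod_{i\geq2}b_i/a_i$, and
$b_1/b_2=(a_1/b_2)v$. At most $K$ values of $v$ are excluded by the condition
$N\nmid m$. Removing $w$ by partial summation, we obtain
\begin{align*}
 \mathcal E\ll K^{2d}(\mathcal D+K)\|\Theta\|_2,\qquad
 \mathcal D:=\sup_{V\leq x,\ \alpha\in\R}
 \Big|\sum_{v\leq V}(-1)^{\Omega(v)}e(\alpha v)\Big|.
\end{align*}

Davenport's theorem \cite{Davenport} gives $\mathcal D\ll_Bx(\log x)^{-B}$ for
every $B$. Under the hypothesis of part~(ii), the theorem of Baker--Harman
\cite{BH} gives $\mathcal D\ll x^{1-\delta_3}$ for some
$\delta_3=\delta_3(\sigma_0)>0$. The estimates for the M\"obius function imply
those for the Liouville function, by convolution with the indicator of the
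squares. Since $\sqrt N<x\leq NK$, the second term in
Proposition~\ref{prop:sieve}(ii) is
\begin{align*}
 \ll xK^{O(1)}(\log N)\Big(\frac{\mathcal D+K}x\Big)^2\|\Theta\|_2^2
 \ll\frac xL\|\Theta\|_2^2,
\end{align*}
provided that $B$ is large enough in part~(i), and that $\delta$ is small enough
in part~(ii). This proves \eqref{eq:hypothesis}.

It remains to restore the multiples of $N$, which occur only when $x\geq N$. By
(a), they contribute $O(N^\theta(x/N)^2)$ to the sum, and this is
$O(\sqrt x/\log N)$ if $\delta$ is small. The theorem follows, because
$D_q(L)\asymp D_q(\log3x)$ in part~(i), and $D_q(L)\asymp_\delta D_q(x)$ in
part~(ii). \qed

\begin{thebibliography}{HLW26}

\bibitem[BH91]{BH} R.~C. Baker and G.~Harman, \emph{Exponential sums formed
with the M\"obius function}, J. London Math. Soc. (2) 43 (1991), 193--198.

\bibitem[Blo23]{Blomer} V.~Blomer, \emph{Density theorems for $GL(n)$},
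Invent. Math. 232 (2023), 783--811.

\bibitem[Dav37]{Davenport} H.~Davenport, \emph{On some infinite series
involving arithmetical functions (II)}, Quart. J. Math. 8 (1937), 313--320.

\bibitem[GW25]{GW} O.~Gorodetsky and M.~D. Wong, \emph{A short proof of
Helson's conjecture}, Bull. Lond. Math. Soc. 57 (2025).

\bibitem[HLW26]{HLW} J.~Hamdan, S.-K. Leung and M.~D. Wong, \emph{Low moments
of Hecke eigenvalue sums}, arXiv:2609.15937.

\bibitem[Har20]{HarperLow} A.~J. Harper, \emph{Moments of random multiplicative
functions, I: Low moments, better than squareroot cancellation, and critical
multiplicative chaos}, Forum Math. Pi 8 (2020), e1.

\bibitem[Har23]{HarperChar} A.~J. Harper, \emph{The typical size of character
and zeta sums is $o(\sqrt x)$}, arXiv:2301.04390.

\bibitem[Har26]{HarperLower} A.~J. Harper, \emph{Lower bounds for low moments
of character sums, I: Short sums with general multiplicative weights},
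arXiv:2607.01184.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory},
Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[IL07]{IL} H.~Iwaniec and X.~Li, \emph{The orthogonality of Hecke
eigenvalues}, Compos. Math. 143 (2007), 541--565.

\bibitem[Jan21]{Jana} S.~Jana, \emph{Applications of analytic newvectors for
$GL(n)$}, Math. Ann. 380 (2021), 915--952.

\bibitem[Leu26]{Leung} S.-K. Leung, \emph{Low moments of automorphic random
multiplicative function sums}, arXiv:2609.20460.

\bibitem[LV07]{LV} E.~Lindenstrauss and A.~Venkatesh, \emph{Existence and
Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007), 220--251.

\bibitem[LRS99]{LRS} W.~Luo, Z.~Rudnick and P.~Sarnak, \emph{On the generalized
Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, Part~2 (1999),
301--310.

\bibitem[Miy14]{Miyauchi} M.~Miyauchi, \emph{Whittaker functions associated to
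newforms for $GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014),
17--24.

\bibitem[MS04]{MS} W.~M\"uller and B.~Speh, \emph{Absolute convergence of the
spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14
(2004), 58--93.

\bibitem[Shi76]{Shintani} T.~Shintani, \emph{On an explicit formula for class-1
``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52
(1976), 180--182.

\bibitem[Sta02]{Stade} E.~Stade, \emph{Archimedean $L$-factors on
$GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127
(2002), 201--219.

\bibitem[WX24]{WX} V.~Y. Wang and M.~W. Xu, \emph{Harper's beyond square-root
conjecture}, arXiv:2405.04094.

\bibitem[XZ26]{XZ} M.~W. Xu and J.~Zheng, \emph{The typical size of Hecke
eigenvalue sums is $o(\sqrt x)$}, arXiv:2609.14915.

\bibitem[Zha14]{Zhang} W.~Zhang, \emph{Automorphic period and the central value
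of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014), 541--612.

\end{thebibliography}

\end{document}
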